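\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\ep}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\la}{\Lambda}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title{On the Muskat problem:\\ partial regularity in 2D and 3D for slopes of any size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We develop a local regularity theory for weak solutions of the Muskat problem whose interface is a graph, with no restriction on the size of the slope. An interface that is close to a non-vertical plane at one scale and at one time becomes real analytic shortly afterwards. We deduce that every such solution is, at almost every point of space-time, either analytic or not pointwise Lipschitz. Lipschitz solutions of any slope are analytic outside a closed set of positive codimension, and a power of their curvature is locally integrable. We also obtain global analytic solutions for data of arbitrary slope that are small in the Zygmund class.
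\end{abstract}

\section{Introduction}

Two incompressible fluids with equal viscosities and different constant densities fill a porous medium and meet along a sharp interface. The motion of this interface under gravity is the Muskat problem \cite{Muskat}. We write $X=(x,z)\in\R^d\times\R$ and $e=(0,1)$, so that $d=1$ is the 2D problem and $d=2$ is the 3D problem. In suitable units the density $\rho$, the velocity $u$ and the pressure $P$ satisfy
\begin{equation}\label{ipm}
\rho_t+\grad\cdot(\rho u)=0,\qquad u+\grad P=-\rho e,\qquad \grad\cdot u=0.
\end{equation}
In the stable regime the heavy fluid lies below a graph:
\begin{equation}\label{density}
\rho=\one_{\{z<f(x,t)\}}.
\end{equation}
In the whole space a smooth interface then solves the contour equation \cite{CG}
\begin{equation}\label{contour}
f_t(x)=c_d\,PV\!\int_{\R^d}\frac{(\grad f(x)-\grad f(x-y))\cdot y}{[|y|^2+(f(x)-f(x-y))^2]^{(d+1)/2}}\,dy,\qquad c_d=\frac1{|\mathbb S^d|}.
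\end{equation}
Its linearization at the plane $\ell(x)=a\cdot x$ is $h_t+\la_ah=0$, where
\begin{equation}\label{La}
\la_ah(x)=c_d\,PV\!\int_{\R^d}\frac{h(x)-h(x-y)}{[|y|^2+(a\cdot y)^2]^{(d+1)/2}}\,dy.
\end{equation}
For every $a$, a linear change of variables turns $\la_a$ into a positive multiple of $(-\Delta)^{1/2}$. The slope is invariant under the scaling $f\mapsto f(\lambda x,\lambda t)/\lambda$ of \eqref{contour}, and the question is how much of this linear smoothing survives when the slope is large.

Constantin, C\'ordoba, Gancedo and Strain \cite{CCGS} constructed global Lipschitz weak solutions in 2D for slopes below $1$. With Rodr\'iguez-Piazza \cite{CCGRS} they did so in 3D for slopes below $1/3$. Cameron \cite{Cam1,Cam2} obtained global smooth solutions for slopes below $1$ in 2D and below $1/\sqrt5$ in 3D. These results rest on a maximum principle for the slope, which fails in general: a graph can turn over \cite{CCFGL} and later lose smoothness \cite{CCFG}. For large slopes the known regularity theorems require further control of the slope at small scales. This may be uniform continuity \cite{CGSV,CNX}, a local bound on its oscillation \cite{CCHNX}, or a critical Sobolev or Besov norm \cite{CL,GL,AN,AMW}. Cameron \cite{Cam3} showed that a periodic classical solution is global if its slope stays bounded for long enough, and Shi \cite{Shi} proved that sufficiently smooth 2D solutions are analytic away from turnover points. A regularity theory that assumes only a bound on the slope is posed as an open problem in \cite{CGSV}. As far as we know, a Lipschitz weak solution of large slope was not known to be smooth anywhere.

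We show that such a solution is analytic almost everywhere, and that the same conclusion holds under much less than a Lipschitz bound. Section \ref{sec:L2} contains an $L^2$ inequality for the part of the interface that lies above a barrier. It is valid for any measurable $f$. In Section \ref{sec:flat} we prove that an interface lying within distance $\delta R$ of a plane, in a ball of radius $R$, is analytic in a smaller ball for $C\delta R\le t\le R/C$. In Section \ref{sec:ae} we deduce that for \emph{every} weak solution of the form \eqref{density}, and for almost every $(x,t)$,
$$
\text{either $f$ is analytic in space near $(x,t)$,}\qquad\text{or}\quad\limsup_{x'\to x}\frac{|f(x',t)-f(x,t)|}{|x'-x|}=\infty.
$$
In Section \ref{sec:lip} we assume $|\grad f|\le L$, with $L$ arbitrary, and find $\gamma=\gamma(d,L)>0$ such that locally in space-time
$$
\dim(\text{singular set})\le d+1-\gamma,\qquad |\{|\grad^2f|>\lambda\}|\le C\lambda^{-\gamma}.
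$$
All these theorems are local and hold for every $d\geq1$. They therefore apply in containers and to the graph portions of a turned interface. Finally, Section \ref{sec:global} gives global analytic solutions for data of any slope that are small in the Zygmund class. We do not prove that the singular set of a Lipschitz solution is empty, and our constants are not explicit.

Regularity theorems for flat free boundaries usually rely on a comparison principle, as in \cite{CJK} for the one-phase problem. Here the linearization at a steep curved interface has a kernel that changes sign. Our substitute is a consequence of Gauss's law: the flux of heavy fluid through a smooth surface has a good sign, up to an error controlled by the curvature of that surface alone. We combine this with several known ideas. Improvement of flatness by compactness follows \cite{Sav,CRS}, the use of the nonlocal term in the barrier argument follows \cite{Sil}, and the moving frames come from \cite{CV}. Analyticity is obtained with the parameter trick of \cite{Ang,EPS}. The passage from flatness to a dimension bound through porosity is in the spirit of \cite{KM,ASS}. That flatness descends from large to small scales in the Muskat problem was used, globally and under a slope bound, in \cite{Cam3}.

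\section{An $L^2$ inequality above a barrier}\label{sec:L2}

In this section we fix the notion of solution and prove two estimates that need no regularity of the interface. Balls of $\R^d$ and $\R^{d+1}$ are denoted by $B_r$ and $\BB_r$. A number $L\ge1$ is fixed, all planes have slope at most $L+1$, and constants $C,c>0$ depend only on $d$ and $L$ unless we say otherwise.

Let $O\subset\R^{d+1}$ be open and convex and let $I$ be an interval. A \emph{solution} in $O\times I$ is a distributional solution of \eqref{ipm} such that $u\in L^\infty(I;L^2(O))$ and $\rho$ takes the values $0,1$ and is nonincreasing in $z$. Thus $\rho$ has the form \eqref{density} with $f$ merely measurable. Lipschitz test functions are admissible. We use the representative of $\rho$ that is weakly continuous in time, and likewise for $f$ when bounding it at a fixed time. Solutions are preserved by scaling, by the reflection $(z,\rho,u\cdot e)\mapsto(-z,1-\rho,-u\cdot e)$, and by the change of frame
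$$
\rho(X+Y(t),t),\qquad u(X+Y(t),t)-Y'(t),
$$
for any Lipschitz path $Y$.

Let $K(Z)=c_dZ/|Z|^{d+1}$. If $F:\R^d\to\R$ is measurable and $F-\ell$ is bounded for some $\ell(x)=a\cdot x$, set
\begin{equation}\label{U}
v[F](X)=PV\!\int_{\R^d}K\big((x',F(x'))-X\big)\,dx',\qquad U[F]=v[F]-\big(\one_{\{z<F\}}-\tfrac12\big)e.
\end{equation}
The principal value at infinity exists because $K$ is odd. The field $v[F]$ is the gradient of the Newtonian potential of the measure $-\partial_z\one_{\{z<F\}}$. Hence $U[F]$ is divergence free and $U[F]+\one_{\{z<F\}}e$ is a gradient. With $N=(-a,1)$ we have $U[\ell]=\pm\frac12(e-N/|N|^2)$ above and below the plane. If $F-\ell$ has compact support, $U[F]-U[\ell]$ is the Leray projection of $(\one_{\{z<\ell\}}-\one_{\{z<F\}})e$.

We call a field \emph{harmonic} if it is divergence and curl free. If $F_1=F_2$ in $B_{2r}$, then $U[F_1]-U[F_2]$ is harmonic in $B_{2r}\times\R$, and the mean value theorem gives
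\begin{equation}\label{far}
\big|\grad^j(U[F_1]-U[F_2])\big|\le C\int_{|x'|>2r}\frac{|F_1-F_2|}{|x'|^{d+1+j}}\,dx'\quad\text{in }B_r\times\R,\qquad j=0,1.
\end{equation}
A \emph{solution in the whole space} is one with $f$ bounded and $u=U[f]$.

Let $D=\{|x|<1,\ |z-\ell(x)|<1\}$ and $0<\ep\le1/10$. We say that $(F,W)$ is an \emph{$\ep$-flat pair} of slope $a$ on $I$ if
\begin{itemize}
\item $|F-\ell|\le\ep$ in $\R^d\times I$;
\item $W(\cdot,t)$ is harmonic in $D$ and $|W|\le\ep$;
\item $\rho=\one_{\{z<F\}}$ and $u=U[F]+W$ form a solution in $D\times I$.
\end{itemize}

\begin{lemma}\label{barrier}
Let $(F,W)$ be an $\ep$-flat pair. Let $\psi$ be Lipschitz in $t$ and $C^2$ in $x$, with $|\psi|\le1/2$. Suppose that outside $B_{7/8}$ it is independent of $x$ and at least $\ep$. Put $\varphi=\ell+\psi$, $w=F-\varphi$, $X_\sigma=(x,\varphi(x)+\sigma)$ and $X'=(x',F(x'))$. Then
\begin{multline}\label{barineq}
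\frac12\frac d{dt}\int w_+^2\,dx+c_d\int_0^\infty\!\!\int_{\{w(x)>\sigma\}}\int_{\R^d}\frac{(\sigma-w(x'))_+}{|X'-X_\sigma|^{d+1}}\,dx'\,dx\,d\sigma\\
\le\int w_+\big(C\ep+C\|\grad^2\psi\|_{L^\infty}-\psi_t\big)\,dx.
\end{multline}
\end{lemma}

\begin{proof}
We test the first equation of \eqref{ipm} with $(z-\varphi)_+$, whose product with $\rho$ has compact support in $D$. With $S=S_\sigma=\{w>\sigma\}$ and $N_\varphi=(-\grad\varphi,1)$ this gives
$$
\frac12\frac d{dt}\int w_+^2\,dx=\int_0^\infty\!\!\int_{S}\big(N_\varphi\cdot u(X_\sigma)-\psi_t\big)\,dx\,d\sigma.
$$
The contribution of $W$ is bounded by the right side of \eqref{barineq}. For $U[F]$ put
$$
p(x,x')=N_\varphi(x)\cdot K(X'-X_\sigma)=c_d\,\frac{w(x')-\sigma+r(x,x')}{|X'-X_\sigma|^{d+1}},
$$
where $r(x,x')=\psi(x')-\psi(x)-\grad\psi(x)\cdot(x'-x)$. Since $K$ is locally integrable in $\R^{d+1}$, $p$ is locally integrable in $(x,x')$ for almost every $\sigma$.

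If $x'\in S$, the point $X'$ lies above the surface $z=\varphi+\sigma$, so Gauss's solid angle formula gives $\int_{\R^d}p(x,x')\,dx=1/2$. If $x\in S$, then $\rho(X_\sigma)=1$. Therefore
\begin{align*}
\int_SN_\varphi\cdot U[F](X_\sigma)\,dx&=\int_S\int_{\R^d}p\,dx'\,dx-\frac{|S|}2\\
&=\int_{x\in S}\int_{x'\notin S}p\,dx'\,dx-\int_{x'\in S}\int_{x\notin S}p\,dx\,dx'.
\end{align*}
In the first integral on the last line, the term $w(x')-\sigma$ produces the dissipation in \eqref{barineq}. In the second it has the good sign and we drop it.

The terms with $r$ are at most $C\|\grad^2\psi\|_{L^\infty}|S|$. Indeed, for $x,x'\in B_2$ the integrand is bounded by $C\|\grad^2\psi\|_{L^\infty}|x-x'|^{1-d}$. Outside this region $|r|\le C\|\grad^2\psi\|_{L^\infty}$, except for the term $\grad\psi(x)\cdot(x'-x)$ with $x\in S$ and $|x'|>2$. That term has a bounded principal value, because $(x'-x)|X'-X_\sigma|^{-d-1}$ differs from an odd function of $x'$ by $O(|x'|^{-d-1})$. We conclude with $\int_0^\infty|S_\sigma|\,d\sigma=\int w_+\,dx$.
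\end{proof}

\begin{lemma}\label{linear}
Let $(F,W)$ be an $\ep$-flat pair on $I$, with $|I|\le1$, and let $h=F-\ell$. For $\eta\in C_c^\infty(B_{1/2})$ and $t_1,t_2\in I$,
$$
\Big|\int\eta h\,dx\Big|_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int\big(h\la_a\eta-\eta\,N\cdot W(x,\ell(x),t)\big)\,dx\,dt\Big|\le C\|\eta\|_{C^2}\,\ep^{4/3}.
$$
\end{lemma}

\begin{proof}
Write $\Delta_yh(x)=(h(x)-h(x-y))/|y|$ and $\hat y=y/|y|$. Apply Lemma \ref{barrier} with $\psi=\ep\psi_0(x)$, where $\psi_0=-2$ in $B_{3/4}$ and $\psi_0=2$ outside $B_{7/8}$. For $x,x'\in B_{3/4}$ we have $w>0$ at both points. When $w(x')<\sigma<w(x)$, we also have $|X'-X_\sigma|\le C(|x-x'|+\sigma-w(x'))$. Integrating over these $\sigma$ and in time yields
\begin{equation}\label{cacc}
\int_I\int_{B_{1/2}}\int_{|y|<1/4}|y|^{1-d}\min\{1,|\Delta_yh|^2\}\,dy\,dx\,dt\le C\ep^2.
\end{equation}

Now test \eqref{ipm} with $\Phi=\eta(x)H(z-\ell(x))$, where $H$ is smooth, vanishes below $-3/4$ and equals $1$ above $-1/2$. We get $\frac d{dt}\int\eta h=\int\rho u\cdot\grad\Phi$. By the divergence theorem, $W$ contributes $\int\eta\,N\cdot W(x,\ell(x),t)\,dx+O(\|\eta\|_{C^1}\ep^2)$.

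To treat $U[F]$, suppose first that $h\in C_c^\infty$. Let $A(s)=\int_0^s(1+\tau^2)^{-(d+1)/2}d\tau$, a bounded odd function. The normal velocity $(-\grad F,1)\cdot U[F]$ on the interface is the right side of \eqref{contour}, which equals $\grad\cdot Q[F]$ with
\begin{equation}\label{Q}
Q[F]=c_d\,PV\!\int\frac y{|y|^d}\big(A(\Delta_yF)-A(a\cdot\hat y)\big)\,dy.
\end{equation}
Let $\kappa(y)=c_dy|y|^{-d-1}A'(a\cdot\hat y)$. Integration by parts gives $PV\!\int\kappa(y)\cdot\grad\eta(x+y)\,dy=-\la_a\eta(x)$. So, for any $s>0$,
\begin{align*}
\int\rho\,&U[F]\cdot\grad\Phi\,dX=-\int h\la_a\eta\,dx-\int h(x)\int_{|y|<s}\kappa(y)\cdot\big(\grad\eta(x+y)-\grad\eta(x)\big)\,dy\,dx\\
&-c_d\iint\frac{\grad\eta(x)\cdot y}{|y|^d}\Big(A(a\cdot\hat y+\Delta_yh)-A(a\cdot\hat y)-\one_{\{|y|>s\}}A'(a\cdot\hat y)\Delta_yh\Big)\,dy\,dx.
\end{align*}
Both sides are continuous under bounded almost everywhere convergence of $h$, so the identity holds for measurable $h$.

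The second term on the right is $O(\|\eta\|_{C^2}\ep s)$. In the last term, Taylor's formula bounds the region $|y|>s$ by $C\|\eta\|_{C^1}\ep^2/s$. For $|y|<s$ the bracket is at most $C\min\{1,|\Delta_yh|\}$. By \eqref{cacc} and the Cauchy--Schwarz inequality, this region contributes at most $C\|\eta\|_{C^1}s^{1/2}\ep$ after integration in time. Take $s=\ep^{2/3}$.
\end{proof}

\begin{rem}
The weak solutions of \cite{CCGS,CCGRS} are functions $f\in L^\infty(0,T;W^{1,\infty}(\R^d))$ with $f_t=\grad\cdot Q[f]$ in distributions. They are solutions in our sense. Indeed, for Lipschitz $f$ and $\Phi\in C_c^\infty(\R^{d+1})$, mollification gives $\int\rho\,U[f]\cdot\grad\Phi=-\int Q[f]\cdot\grad_x[\Phi(x,f(x))]$. By the chain rule for $f\in L^2_tH^1_{loc}$ with $f_t\in L^2_tH^{-1}_{loc}$, the right side equals $\frac d{dt}\int\rho\Phi$.
\end{rem}

\section{A regularity result for flat interfaces}\label{sec:flat}

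Here we show that closeness to a plane, at a single time and scale, forces analyticity.

\begin{thm}\label{flat}
Given $L,M\ge1$ there is $C=C(d,L,M)$ with the following property. Let $(\rho,u)$ be a solution in $\BB_R\times(0,T)$ with $\int_{\BB_R}|u|\,dX\le M|\BB_R|$ for almost every $t$. Suppose that, for some $\ell(x)=a\cdot x$ with $|a|\le L$ and some $0\le\delta\le1/C$,
$$
\rho(\cdot,0)=1\ \text{ in }\BB_R\cap\{z<\ell-\delta R\},\qquad\rho(\cdot,0)=0\ \text{ in }\BB_R\cap\{z>\ell+\delta R\}.
$$
Let $E=\{x:(x,\ell(x))\in\BB_{R/4}\}$ and $0<t\le\min\{T,R/C\}$. Then $|f-\ell|\le C(\delta R+t)$ in $E$. If moreover $t\ge C\delta R$, then $f(\cdot,t)$ is real analytic in $E$ and
\begin{equation}\label{anal}
|\grad^k(f-\ell)|\le\Big(\frac{\delta R}t+\sqrt{\frac tR}\Big)C^kk!\,t^{1-k},\qquad k\ge1.
\end{equation}
\end{thm}

\begin{rem}
The initial interface may be discontinuous, and nothing is assumed outside $\BB_R$. The bound on $u$ always holds in a suitable moving frame; see \eqref{bmo}. The monotonicity of $\rho$ in $z$ cannot be dropped, since mixing solutions emanate from stable tilted interfaces \cite{CCF}.
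\end{rem}

The proof has four parts. The first three establish the following proposition, and the last reduces the theorem to it.

\begin{prop}\label{pair}
There is $\ep_0>0$ such that, if $(F,W)$ is an $\ep$-flat pair of slope $|a|\le L$ on $(-1,0)$ with $\ep\le\ep_0$, then $F(\cdot,0)$ is analytic near $0$ and $|\grad^k(F-\ell)(0,0)|\le\ep\,C^kk!$ for $k\ge1$.
\end{prop}

\subsection{Approximation by the linear equation}

\begin{lemma}\label{approx}
For each $\beta\in(0,1)$ there is $\ep_1>0$ such that, for every $\ep$-flat pair on $(-1,0)$ with $\ep\le\ep_1$, there is a function $g$ with
$$
|F-\ell-\ep g|\le\beta\ep,\qquad|g|+|\grad g|+|\grad^2g|+|g_t|+|\grad g_t|\le C\qquad\text{in }B_{1/8}\times(-\tfrac12,0).
$$
The constant $C$ does not depend on $\beta$.
\end{lemma}

\begin{proof}
Suppose that this fails along pairs $(F_n,W_n)$ with $\ep_n\to0$ and slopes $a_n\to a$. Let $g_n=(F_n-\ell_n)/\ep_n$. After passing to a subsequence, $g_n\to g$ and $\ep_n^{-1}N_n\cdot W_n(x,\ell_n(x),t)\to\omega$ weakly* in $L^\infty$. We have $|g|\le1$, and $|\grad^j\omega|\le C_j$ in $B_{1/2}$ because $W_n$ is harmonic. By Lemma \ref{linear},
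$$
g_t+\la_ag=\omega\qquad\text{in }B_{1/2}\times(-1,0).
$$
The fundamental solution of this equation is the Poisson kernel in skew coordinates. The usual interior estimates, obtained from Duhamel's formula for a cutoff of $g$, bound $\grad^jg$ and $\grad^jg_t$ by $C_j$ in $B_{1/4}\times(-\frac34,0)$.

Let $\eta_s$ be a mollifier supported in $B_s$, with $s<1/16$. By Lemma \ref{linear}, $\eta_s*g_n$ differs by $o(1)$ from a function with bounded Lipschitz constant. Hence $\eta_s*g_n\to\eta_s*g$ uniformly in $B_{1/4}\times(-\frac34,0)$.

Choose a cutoff $0\le\zeta\le1$ that equals $1$ in $B_{1/8}\times[-\frac12,0]$ and vanishes for $|x|\ge\frac3{16}$ and for $t\le-\frac58$. Put
$$
G=\zeta(g+\beta)+2(1-\zeta),
$$
so that $G\ge g+\beta$. Apply Lemma \ref{barrier} with $\psi=\ep_nG$. Then $w=\ep_n(g_n-G)$ is positive only where $\zeta\ne0$, and the right side of \eqref{barineq} is at most $C\ep_n\int w_+$. For $w(x)>\sigma>0$, $|x-x'|<s$ and $\ep_n\le s$ we have $|X'-X_\sigma|\le Cs$. So for large $n$,
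$$
\int\frac{(\sigma-w(x'))_+}{|X'-X_\sigma|^{d+1}}\,dx'\ge\frac{c\ep_n}s\,\eta_s*(G-g_n)(x)\ge\frac{c\ep_n\beta}{2s}.
$$
Fix $s$ equal to a small multiple of $\beta$. The dissipation then dominates, and $\int w_+^2$ is nonincreasing. It vanishes for $t\le-\frac58$, so $g_n\le G$. The reflection gives the corresponding lower bound. Thus $|g_n-g|\le\beta$ in $B_{1/8}\times(-\frac12,0)$ for large $n$, a contradiction.
\end{proof}

\subsection{Improvement of flatness}

\begin{lemma}\label{improve}
There are $\theta,\ep_2\in(0,1)$ with the following property. Let $(F,W)$ be an $\ep$-flat pair of slope $a$ on $(-1,0)$, with $\ep\le\ep_2$. Then there are $a'$ with $|a'-a|\le C\ep$ and a Lipschitz path $Y=(y,Y_z)$ with $y(0)=0$ such that the solution, seen in the frame $Y$ and rescaled by $\theta^{-1}$, is given in the unit box by a $\theta^{1/2}\ep$-flat pair of slope $a'$ on $(-1,0)$.
\end{lemma}

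\begin{proof}
We choose $\theta$ small and then $\ep_2$ small in terms of $\theta$. Take $g$ from Lemma \ref{approx} with $\beta=\theta^2$, and set $a'=a+\ep\grad g(0,0)$ and $m(t)=\ep g(0,t)$. For $t\in(-\theta,0)$ and all $x\in\R^d$,
\begin{equation}\label{taylor}
|F(x,t)-a'\cdot x-m(t)|\le C\ep\big(\theta^2+\min\{|x|^2,|x|\}\big).
\end{equation}
Let $G=F$ in $B_{4\theta}$ and $G=a'\cdot x+m(t)$ elsewhere. Then $u=U[G]+W_1$ with $W_1=W+U[F]-U[G]$. By \eqref{far} and \eqref{taylor},
$$
|\grad W_1|\le C\ep\log(1/\theta)\qquad\text{for }|x|<2\theta,\ |z-\ell|<1/2.
$$
At the point $(0,\theta)$, formula \eqref{U} shows that $U[F]$ and $U[G]$ differ by at most $C\ep/\theta$ from the fields of the planes $a\cdot x$ and $a'\cdot x$. Those two fields differ by $O(\ep)$. Hence $V(t)=W_1(0,t)$ satisfies $|V|\le C\ep/\theta$.

Let $Y(t)=(0,m(0))+\int_0^tV$, so that $|Y|\le C\ep$ on $(-\theta,0)$. The new pair is
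$$
F'(x,t)=\frac{G(\theta x+y(\theta t),\theta t)-Y_z(\theta t)}\theta,\qquad W'(X,t)=W_1(\theta X+Y(\theta t),\theta t)-V(\theta t).
$$
It satisfies $|W'|\le C\ep\theta\log(1/\theta)$ in the unit box. By \eqref{taylor},
$$
F'-a'\cdot x=b(t)+O(\ep\theta)\ \text{ in }\R^d,\qquad b(t)=\theta^{-1}(m+a'\cdot y-Y_z)(\theta t).
$$
The function $b$ is continuous, $b(0)=0$ and $|b|\le C\ep/\theta$. In particular the new pair is $(C\ep/\theta)$-flat. Apply Lemma \ref{linear} to it with a fixed $\eta$ of integral one. Since $\int\la_{a'}\eta=0$, we obtain
$$
|b(t)|\le C\ep\theta\log(1/\theta)+C(\ep/\theta)^{4/3}.
$$
For our choice of $\theta$ and $\ep_2$ the pair is therefore $\theta^{1/2}\ep$-flat.
\end{proof}

We iterate the lemma, starting from $|a|\le L$. The slopes change by at most $C\ep\sum_j\theta^{j/2}\le1$, and the horizontal translations vanish at time $0$. This produces affine functions $\ell_j$ with $|F(\cdot,0)-\ell_j|\le\ep\theta^{3j/2}$ in $B_{\theta^j}$. After rescaling by $2$, the same argument applies around any point of $B_{1/2}\times(-\frac12,0]$. Campanato's criterion gives
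\begin{equation}\label{C1a}
\|F(\cdot,t)-\ell\|_{C^{1,1/2}(B_{1/2})}\le C\ep,\qquad-\tfrac12<t\le0.
\end{equation}

\subsection{Analyticity}

The kernel $K(Z)=c_dZ(Z\cdot Z)^{-(d+1)/2}$ is holomorphic, odd and homogeneous on the cone $|{\rm Im}\,Z|<|{\rm Re}\,Z|/2$. We need a classical estimate for it, with complex parametrizations allowed.

\begin{lemma}\label{holder}
There is $r_0>0$ with the following property. Let $\Gamma:\R^d\to\mathbb C^{d+1}$ satisfy $\|\Gamma-(x,a\cdot x)\|_{C^{1,1/2}}\le r_0$, and let $J-1$ be supported in $B_1$ with $\|J-1\|_{C^{1/2}}\le1$. Then $PV\!\int K(\Gamma(x')-\Gamma(x))J(x')\,dx'$ is bounded by $C$ in $C^{1/2}(\R^d)$.
\end{lemma}

\begin{proof}
Call the integrand $k(x,x')$, and let $k_\xi(x,x')=K(D\Gamma(\xi)(x'-x))J(\xi)$. The latter is odd in $x'-x$ and has principal value zero. We have $|k-k_x|\le C|x-x'|^{1/2-d}$. For $|x-x'|>1$, $k$ differs by an integrable function from the odd kernel of the plane. This gives the bound in $L^\infty$.

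Let $r=|x_1-x_2|\le1$, and subtract $k_{x_1}$ from $k$ at both points. For $|x'-x_1|>2r$ and $x$ between $x_1$ and $x_2$,
$$
|\grad_x(k-k_{x_1})|\le C\min\{1,|x'-x_1|^{1/2}\}\,|x'-x_1|^{-d-1},
$$
so this region contributes $Cr^{1/2}$ to the difference. In $|x'-x_1|<2r$, each $(k-k_{x_i})(x_i,\cdot)$ contributes $Cr^{1/2}$. So does $(k_{x_2}-k_{x_1})(x_2,\cdot)$, which is bounded by $Cr^{1/2}|x'-x_2|^{-d}$ and integrates to zero over $B_r(x_2)$.
\end{proof}

The integral is holomorphic in $(\Gamma,J)$ at each point. Being bounded, it is a holomorphic map into $C^{1/2}$.

\begin{proof}[Proof of Proposition \ref{pair}]
We first localize. Multiply $h=F-\ell$ by a cutoff supported in $B_{1/2}$ and equal to $1$ in $B_{2/5}$, and move the change in $U[F]$ into $W$. By \eqref{far} the new $W$ is $O(\ep)$ over $B_{1/5}$. By \eqref{C1a} the interface is now of class $C^{1,1/2}$ for $t>-\frac12$. The jump relations for the single layer potential turn \eqref{ipm} into
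\begin{equation}\label{pointwise}
h_t=(-\grad F,1)\cdot\big(v_F+W(x,F(x),t)\big),
\end{equation}
where $v_F$ is the principal value of $v[F]$ on the interface. The term with $v_F$ vanishes when $h=0$, so by Lemma \ref{holder} the right side is $O(\ep)$ in $C^{1/2}(B_{1/6})$.

Cut off once more, with a function supported in $B_{1/6}\times(-\frac1{10},0]$ and equal to $1$ in $B_{1/10}\times[-\frac1{20},0]$, and rescale by $20$. Let
$$
\mathcal X=L^\infty(-2,0;C^{1,1/2}(\R^d)),\qquad\mathcal Y=L^\infty(-2,0;C^{1/2}(\R^d)).
$$
We may now assume that $h$ vanishes near $t=-2$, that $\|h\|_{\mathcal X}+\|h_t\|_{\mathcal Y}\le C\ep$, and that \eqref{pointwise} holds in $B_1\times(-1,0)$ with $W$ harmonic in $D$ and $|W|\le C\ep$. Take a cutoff $\omega$ supported in $B_{3/4}\times(-1,0]$ and equal to $1$ in $B_{1/2}\times[-\frac12,0]$. Then
$$
h_t=(-\grad F,1)\cdot\big(v_F+\omega W(x,F(x),t)\big)+H\qquad\text{in }\R^d\times(-2,0),
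$$
where $\|H\|_{\mathcal Y}\le C\ep$ and $H=0$ in $B_{1/2}\times[-\frac12,0]$.

Let $\zeta$ be a cutoff supported in $B_{1/2}\times(-\frac12,0]$ and equal to $1$ near $(0,0)$. For small $\lambda\in\R^d$ put $\Theta=x+\lambda\zeta(x,t)$ and $q=h(\Theta,t)$. Composition with $\Theta$ changes neither $H$ nor $\omega$. Hence $q_t=\mathcal M(\lambda,q)+H$, where
$$
\mathcal M(\lambda,q)=\zeta_t\,\lambda\cdot p+(-a-p,1)\cdot\Big(PV\!\int K(\Gamma(x')-\Gamma(x))\det D\Theta(x')\,dx'+\omega W(\Gamma,t)\Big),
$$
with $p=(D\Theta)^{-T}\grad q$ and $\Gamma=(\Theta,a\cdot\Theta+q)$.

The harmonic field $W$ extends holomorphically, with bound $C\ep$, to a fixed complex neighborhood of $\{(x,\ell(x)):|x|\le3/4\}$. With Lemma \ref{holder}, this shows that $\mathcal M$ is a bounded holomorphic map into $\mathcal Y$ on a fixed ball of $\mathbb C^d\times\mathcal X$ (complexified). Without the term $W$, it vanishes at $q=0$ for all $\lambda$, and its derivative in $q$ at the origin is $-\la_a$. So $\mathcal R=\mathcal M+\la_aq+H$ satisfies
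$$
\|\mathcal R(\lambda,0)\|_{\mathcal Y}\le C\ep,\qquad\|D_q\mathcal R(\lambda,q)\|\le C(\ep+|\lambda|+\|q\|_{\mathcal X}).
$$

Let $\mathcal S$ be the solution operator of $\partial_t+\la_a$ with zero data at $t=-2$. It is bounded from $\mathcal Y$ to $\mathcal X$, because $e^{-t\la_a}$ has $L^\infty$ operator norm at most $Ce^{-c2^jt}$ on frequencies $|\xi|\sim2^j$. Thus, for $\ep$ small and complex $|\lambda|<c$, the map $q\mapsto\mathcal S\mathcal R(\lambda,q)$ is a contraction on a fixed ball of $\mathcal X$. Its fixed point $q_\lambda$ is holomorphic in $\lambda$ and has norm at most $C\ep$. For real $\lambda$, uniqueness gives $q_\lambda=h(\Theta,t)$, which equals $h(x+\lambda,t)$ near $(0,0)$. Cauchy's estimates in $\lambda$ and the continuity of $h$ in time finish the proof.
\end{proof}

\subsection{Propagation of flatness}

We now prove Theorem \ref{flat}. By scaling $R=1$, and constants may depend on $M$.

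\medskip\noindent\emph{Step 1: finite speed of propagation.} Fix a time and let $\mu=-\partial_z\rho\ge0$ in $\BB_1$. The horizontal projection of $\mu$ is at most Lebesgue measure. Write
$$
u=v-\rho e+W,\qquad v(X)=\int K(X'-X)\,d\mu(X').
$$
The field $W$ is harmonic and bounded in $L^1(\BB_1)$, so $|W|\le C$ in $\BB_{3/4}$.

Take a ball $\BB_r(Z)\subset\BB_{3/4}$ with $\frac1{20}\le r\le\frac1{10}$. Let $\nu$ be its inner normal, and let $\Sigma$ be the part of its boundary where $\rho=1$. We claim that, for almost every $r$,
\begin{equation}\label{inflow}
\int_\Sigma u\cdot\nu\,dS\le C|\Sigma|.
\end{equation}
If $X'$ is outside the ball and $X$ is on its boundary, then $\nu\cdot(X'-X)\le|X'-X|^2/(2r)$. So the part of $\mu$ outside the ball contributes at most $C\int_{B_1}|x-x'|^{1-d}dx'\le C$ to $v\cdot\nu$. If $X'$ is inside, $\nu\cdot K(X'-X)$ is nonnegative and has integral $1$ over the sphere. So the rest of $\mu$ contributes at most $\mu(\BB_r(Z))$ to the flux. A vertical line on which $\rho$ jumps inside the ball meets the lower hemisphere in $\Sigma$. Therefore $\mu(\BB_r(Z))\le|\Sigma|$, and \eqref{inflow} follows.

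Test \eqref{ipm} with $\Phi=\min\{(\frac1{10}-Ct-|X-Z|)_+,\frac1{40}\}$, for $Ct\le\frac1{40}$. By \eqref{inflow}, $\int\rho\Phi$ is nonincreasing. Thus if $\rho(\cdot,0)=0$ in $\BB_{1/10}(Z)$, then $\rho(\cdot,t)=0$ in $\BB_{1/10-Ct}(Z)$. Apply this to all such balls above the initial slab, and use the reflection below it. We obtain
\begin{equation}\label{speed}
|f-\ell|\le C(\delta+t)\qquad\text{for }(x,\ell(x))\in\BB_{2/5},\ t\le1/C.
\end{equation}

\medskip\noindent\emph{Step 2: reduction to a flat pair.} Fix $x_1\in E$ and a small time $t_1\ge\delta$, $t_1>0$. Translate along the plane so that $x_1=0$, and put $r=\sqrt{t_1}$. Let $F_1=f$ in a ball $B_c$ and $F_1=\ell$ outside it. The field $W_1=u-U[F_1]$ is harmonic in a fixed neighborhood of the origin and is bounded there in $L^1$. So $|W_1|+|\grad W_1|\le C$ in a smaller one.

Pass to the frame $Y=(y,Y_z)$ with $Y'=W_1(0,t)$, $y(t_1)=0$ and $N\cdot Y(0)=0$. Then $|Y|\le Ct_1$ on $(0,t_1)$. In this frame $u=U[F_2]+W_2$ near the origin, and by \eqref{speed}
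$$
|F_2-\ell|\le Cr^2,\qquad|F_2(\cdot,0)-\ell|\le\delta,\qquad|W_2(X,t)|\le C(|X|+r^2).
$$
After rescaling by $1/r$, this is an $\ep$-flat pair on $(0,r)$ with $\ep=Cr$. Apply Lemma \ref{barrier} with
$$
\psi=\delta/r+\ep\psi_0(x)+C_1\ep t,
$$
where $0\le\psi_0\le1$, $\psi_0=0$ in $B_{1/2}$ and $\psi_0=1$ outside $B_{3/4}$. If $C_1$ is large, the right side of \eqref{barineq} is nonpositive, so $w_+$ remains zero. With the reflection, and undoing the scaling,
$$
|F_2-\ell|\le\delta+Cr^3\qquad\text{in }B_{r/2}\times(0,t_1).
$$

Let $F_3=F_2$ in $B_{r/2}$ and $F_3=\ell$ elsewhere. By \eqref{far}, $W_3=W_2+U[F_2]-U[F_3]$ is $O(r)$ in the box of size $t_1=r^2$. Rescaling by $1/t_1$, we get a flat pair on $(0,1)$ with parameter $C(\delta/t_1+\sqrt{t_1})$. This is below $\ep_0$ when $C\delta\le t_1\le1/C$. Proposition \ref{pair} then gives \eqref{anal} at $(x_1,t_1)$. \hfill$\Box$

\section{Regularity almost everywhere}\label{sec:ae}

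Let $\Omega\subset\R^d$ be a ball and let $J$, $I$ be bounded open intervals. We consider a solution in $\Omega\times J\times I$ given by a measurable function $f:\Omega\times I\to J$. A point $(x,t)$ is \emph{regular} if, in a space-time neighborhood of it, $f$ agrees almost everywhere with a continuous function satisfying $|\grad^kf|\le A^kk!$ for some $A$ and all $k\ge1$. The remaining points form the \emph{singular set}, which is relatively closed.

\begin{thm}\label{ae}
For almost every $(x,t)\in\Omega\times I$, either $(x,t)$ is regular or
$$
\limsup_{x'\to x}\frac{|f(x',t)-f(x,t)|}{|x'-x|}=\infty.
$$
\end{thm}

\begin{rem}
The singular set therefore has measure zero whenever $f(\cdot,t)$ is differentiable almost everywhere for almost every $t$. This covers Lipschitz interfaces, interfaces in $W^{1,p}$ with $p>d$, and in 2D all graphs of finite length. No bound that is uniform in time is needed.
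\end{rem}

\begin{rem}
The map $(\rho,u,t)\mapsto(1-\rho,-u,-t)$ preserves \eqref{ipm} and exchanges the stable and unstable regimes. So Theorems \ref{ae} and \ref{lip} also hold when the heavy fluid lies above the graph.
\end{rem}

We first remove the hypothesis on $u$ from Theorem \ref{flat}. Up to a harmonic field, $u(\cdot,t)$ is the Leray projection of a function bounded by $1$. Hence it is locally in $BMO$. Let $u_R$ be its mollification with a smooth kernel supported in $\BB_R$. There is $M=M(d)$ such that, for $X$ in a compact set, $s\le R\le R_0$ and almost every $t$,
\begin{equation}\label{bmo}
\begin{gathered}
\frac1{|\BB_R|}\int_{\BB_R(X)}|u-u_R(X)|\le M,\qquad|\grad u_R(X)|\le\frac MR,\\
|u_R(X)-u_s(X)|\le M\Big(1+\log\frac Rs\Big),\qquad|u_R(X)|\le M\log\frac1R.
\end{gathered}
\end{equation}
Here $R_0$ depends on the compact set, the domain and $\|u\|_{L^\infty L^2}$. For a solution in the whole space, the first three bounds hold for all $R$. We now apply Theorem \ref{flat} with $\delta=\tau^2$, in the frame of a trajectory of $u_R$, and obtain the following.

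\begin{lemma}\label{tube}
Let $\tau$ be small in terms of $d$ and $L$, and let $R$ be small. Suppose that
\begin{equation}\label{flatR}
|f(x,t_0)-z_0-a\cdot(x-x_0)|\le\tau^2R\quad\text{in }B_R(x_0),\qquad|a|\le L.
\end{equation}
Let $Y=(y,Y_z)$ solve $Y'=u_R(Y,t)$ with $Y(t_0)=(x_0,z_0)$. For $0\le t-t_0\le2\tau R$, the graph of $f(\cdot,t)$ over $B_{cR}(y(t))$ lies in $\BB_{R/4}(Y(t))$. For $\tau R/2<t-t_0<2\tau R$ and $x\in B_{cR}(y(t))$, the point $(x,t)$ is regular and
$$
|\grad f-a|\le C\sqrt\tau,\qquad|\grad^kf|\le C^kk!\,(\tau R)^{1-k}\quad(k\ge2).
$$
The constants $c$ and $C$ do not depend on $\tau$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ae}]
Fix $L$, and fix $\tau$ as in Lemma \ref{tube} with $M\tau\le1/2$. Let $G_t$ be the set of $x$ such that $(x,t)$ is regular. Let $D_t$ be the set where $f(\cdot,t)$ is differentiable with gradient of norm at most $L$. By Stepanov's theorem it suffices to prove that $|D_t\setminus G_t|=0$ for almost every $t$.

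Take a ball $V\Subset\Omega$ and a time $t_0$ at which \eqref{density} holds. Let $E_j$ be the set of $x_0\in V$ with the following two properties. The point $(x_0,f(x_0,t_0))$ is at distance at least $1/j$ from the boundary of $V\times J$, and \eqref{flatR} holds with $z_0=f(x_0,t_0)$ and some $a$ for all $R\le1/j$. These sets increase, and their union contains $D_{t_0}\cap V$.

For small $R$ choose a maximal $2R$-separated family $x_1,\dots,x_n$ in $E_j$. Then $nR^d\ge c|E_j|$, in the sense of outer measure. Let $Y_i$ be the corresponding trajectories and let $t=t_0+\tau R$. By \eqref{bmo} and Gronwall's inequality the points $Y_i(t)$ are $R$-separated, so the balls $\BB_{R/4}(Y_i(t))$ are disjoint. Each of them contains the graph over $B_{cR}(y_i(t))$. Since $f(\cdot,t)$ is single valued, these discs are disjoint too. They lie in $G_t$. They also lie in $V$, because the trajectories move by $O(R\log(1/R))$. Letting $R\to0$ and then $j\to\infty$,
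$$
\liminf_{t\downarrow t_0}|G_t\cap V|\ge c\,|D_{t_0}\cap V|.
$$

For almost every $t_0$, the measurable function $t\mapsto|G_t\cap V|$ is approximately continuous at $t_0$ for every ball $V$ with rational center and radius. For such $t_0$ we get $|G_{t_0}\cap V|\ge c|D_{t_0}\cap V|$ for all these balls. This is impossible near a density point of $D_{t_0}\setminus G_{t_0}$, so that set is null.
\end{proof}

\section{Partial regularity for bounded slope}\label{sec:lip}

We keep the setting of Section \ref{sec:ae}. A bound on the slope, however large, makes the previous theorem quantitative.

\begin{thm}\label{lip}
For every $L$ there is $\gamma=\gamma(d,L)>0$ with the following property. Suppose that $|\grad f|\le L$ and that $f$ takes values in a compact interval $J'\subset J$. Let $\mathcal Q\subset\Omega\times I$ be compact. Then the singular set in $\mathcal Q$ has upper Minkowski dimension, and hence Hausdorff dimension, at most $d+1-\gamma$. Moreover
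$$
\big|\{(x,t)\in\mathcal Q:|\grad^2f(x,t)|>\lambda\}\big|\le C\lambda^{-\gamma},\qquad\lambda\ge1,
$$
where $C$ depends only on $d$, $L$, the sets $\mathcal Q,\Omega,I,J',J$, and $\|u\|_{L^\infty L^2}$.
\end{thm}

\begin{rem}
The Hessian is computed on the regular set. It belongs to $L^p_{loc}$ for $p<\gamma$. For smooth solutions this is an a priori estimate of the curvature that involves no derivative of $f$ beyond the first.
\end{rem}

\begin{proof}
Here $f$ is continuous, being Lipschitz in $x$ and weakly continuous in $t$. All radii below are at most a small $r_0$, chosen so that \eqref{bmo} applies. Let $b_r(x,t)$ be the horizontal part of $u_r(x,f(x,t),t)$. This field is Lipschitz in $x$ with constant $C/r$, and
\begin{equation}\label{br}
|b_r(x,t)-b_s(x',t)|\le C\Big(1+\log\frac rs+\frac{|x-x'|}r\Big),\qquad s\le r.
\end{equation}
For $p=(x_0,t_0)$ let $\xi_r^p$ be the trajectory of $b_r$ through $p$, and define
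$$
\cC_r(p)=\{(x,t):|t-t_0|<r,\ |x-\xi_r^p(t)|<r\}.
$$
This is an open set of measure $2|B_1|r^{d+1}$.

\medskip\noindent\emph{Step 1: engulfing.} There is $A=A(d,L)\ge1$ such that
\begin{equation}\label{engulf}
\cC_s(p)\cap\cC_{s'}(p')\ne\emptyset,\quad r\ge A\max\{s,s'\}\quad\Longrightarrow\quad\cC_{s'}(p')\subset\cC_r(p).
\end{equation}
Indeed, let $\sigma=\max\{s,s'\}$. Compare $\xi_r^p$ with $\xi_s^p$ up to a time of intersection, and with $\xi_{s'}^{p'}$ from that time on. By \eqref{br} and Gronwall's inequality, $\cC_{s'}(p')$ stays within $C\sigma(1+\log(r/\sigma))$ of $\xi_r^p$. This is less than $r$ if $A$ is large.

\medskip\noindent\emph{Step 2: holes.} We claim that there is $\theta=\theta(d,L)>0$ such that every $\cC_r(p)$ contains some $\cC_{\theta r}(p')$ made of regular points, on which $|\grad^2f|\le C/r$.

For each $\tau>0$ there is $c_1>0$ such that every $L$-Lipschitz function on $B_1$ satisfies \eqref{flatR} in some ball $B_R(x_1)\subset B_1$ with $R\ge c_1$. Otherwise a sequence of counterexamples would converge uniformly to a Lipschitz function, and a point of differentiability of the limit would give a contradiction.

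Apply this to $f(\cdot,t_0)$ in $B_{r/4}(x_0)$, and let $Y$ be the trajectory of Lemma \ref{tube} for the resulting ball, so that $c_1r/4\le R\le r/4$. Since $Y$ stays within $R/4$ of the graph point above $y$, we have $|y'-b_R(y,t)|\le C$. By \eqref{br}, during the time $2\tau R$ the distance from $y$ to $\xi_r^p$ grows by at most
$$
C\tau R\big(1+\log(r/R)\big)\le C\tau r.
$$
Fix $\tau$ so that this is at most $r/4$. The regular tube of Lemma \ref{tube} then lies in $\cC_r(p)$. Let $p'=(y(t'),t')$ with $t'=t_0+\tau R$. By \eqref{br} again, the tube contains $\cC_{\theta r}(p')$ if $\theta$ is small. This proves the claim.

\medskip\noindent\emph{Step 3: covering.} Let $S$ be the set of points of $\mathcal Q$ that are singular or have $|\grad^2f|>\lambda$, and put $S^r=\bigcup_{p\in S}\cC_r(p)$. Let $r\ge C/\lambda$ and $s=\theta r/A$. Choose a maximal disjoint family $\cC_r(p_1),\dots,\cC_r(p_n)$ with $p_i\in S$. By \eqref{engulf}, $S^s\subset S^r\subset\bigcup_i\cC_{Ar}(p_i)$.

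By Step 2, each $\cC_r(p_i)$ contains a cylinder $\cC_{\theta r}(p_i')$ that misses $S$. By \eqref{engulf}, $\cC_s(p_i')$ lies in this cylinder and misses $S^s$. Therefore
$$
|S^r|-|S^s|\ge2n|B_1|s^{d+1}\ge(\theta/A^2)^{d+1}|S^r|.
$$
Iterating from $r_0$ gives $|S^r|\le Cr^\gamma$ for $C/\lambda\le r\le r_0$, with $\gamma=\gamma(d,L)>0$. The choice $r=C/\lambda$ proves the curvature estimate.

For the singular set alone the bound holds for all $r\le r_0$. By the last inequality in \eqref{bmo}, $\cC_r(p)$ contains the Euclidean ball of radius $cr/\log(1/r)$ about $p$. So the $\sigma$-neighborhood of the singular set in $\mathcal Q$ has measure at most $C(\sigma\log(1/\sigma))^\gamma$. This is the dimension bound.
\end{proof}

\section{Global existence for initial data in the Zygmund class}\label{sec:global}

We close with data that are flat at all scales, for which there is no singular set. Consider the scale invariant seminorm
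$$
[f]_*=\sup_{x,\,y\ne0}\frac{|f(x+y)-2f(x)+f(x-y)|}{|y|}.
$$

\begin{thm}\label{global}
Let $d=1$ or $2$. For every $L$ there is $\delta_0>0$ with the following property. If $f_0\in W^{1,\infty}(\R^d)$, $\|\grad f_0\|_{L^\infty}\le L$ and $[f_0]_*\le\delta_0$, then there is a solution in the whole space with initial data $f_0$ for all $t>0$. Every such solution is analytic in $x$ for $t>0$ and satisfies
\begin{equation}\label{decay}
\|\grad f(t)\|_{L^\infty}\le L+1,\qquad\|\grad^kf(t)\|_{L^\infty}\le C^kk!\,t^{1-k}\quad(k\ge2).
\end{equation}
\end{thm}

\begin{rem}
The seminorm $[f]_*$ is that of $\dot B^1_{\infty,\infty}$. It is controlled by the Wiener norm used in \cite{CCGRS}, by the $\dot H^{1+d/2}$ norm used in \cite{CL,GL,AN}, and by $\|\grad f\|_{BMO}$. Unlike several of those results, the theorem gives no explicit constant and does not assert uniqueness for rough data.
\end{rem}

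\begin{proof}
We begin with \eqref{decay}. Fix $\tau$ as in Lemma \ref{tube} for the slope bound $L+\frac12$, with $C\sqrt\tau\le\frac12$. Let $\eta_R$ be an even mollifier. The standard estimates in the Zygmund class give
$$
\|f_0-\eta_R*f_0\|_{L^\infty}+R^2\|\grad^2\eta_R*f_0\|_{L^\infty}\le CR\,[f_0]_*.
$$
So if $\delta_0$ is a small multiple of $\tau^2$, then \eqref{flatR} holds at $t_0=0$ for every $x_0$ and $R$, with $z_0=\eta_R*f_0(x_0)$ and $a=\grad\eta_R*f_0(x_0)$.

Given $t>0$, take $R=t/\tau$. In the whole space Lemma \ref{tube} holds for all $R$, and its estimates at time $t$ use the solution only up to that time. The map $x_0\mapsto y(t)$ is continuous, and it is at bounded distance from the identity because $u_R$ is bounded. By Brouwer's theorem it is onto. Lemma \ref{tube} now gives \eqref{decay} at every point. The same argument works for data with slope at most $L+\frac12$ and seminorm at most $2\delta_0$.

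For existence, let $f_0^n(x)=\zeta(x/n)\,\eta_{1/n}*f_0(x)$, where $\zeta$ is a cutoff. These functions are smooth and compactly supported. Their slopes are at most $L+O(1/n)$, and $[f_0^n]_*\le\delta_0+O(1/n)$. Each of them generates a local classical solution $f^n$, which persists as long as its $C^3$ norm stays bounded; see \cite{CG}, \cite[Section 3]{CCGRS} and \cite{CGSV}. By the maximum principle \cite{CG2}, $\|f^n(t)\|_{L^\infty}\le\|f_0\|_{L^\infty}$. Together with \eqref{decay}, this shows that $f^n$ is global for large $n$.

The functions $f^n$ are uniformly Lipschitz in $x$ and, by \eqref{ipm}, weakly equicontinuous in $t$. A subsequence converges locally uniformly in $\R^d\times[0,\infty)$ to some $f$. Then $U[f^n]\to U[f]$ in $L^2_{loc}$, and $f$ is a solution with initial data $f_0$.
\end{proof}

\end{document}
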